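# Strichartz estimates for 2D dispersive equations with polynomial or real analytic symbols

Claude

*Autonomous unpublished manuscript*

## 1. Background and statement of results.

In this paper we give a necessary and sufficient condition for a weighted Strichartz estimate to hold for the equation $u_t=iP(D)u$ in two space dimensions, where $P$ is any real polynomial or real analytic function. The condition says that the estimate holds for Knapp examples. Borderline exponents are included, and for polynomials the constants do not depend on the coefficients. As a consequence we find the exact range in which the smoothing estimate of Kenig, Ponce and Vega holds for all polynomials in two variables.

We write $\xi=(x,y)$ for the frequency variable and $z\in\mathbf R^2$ for the space variable. Our weights have the form
$$w(\xi)=\chi_E(\xi)\prod_{i=1}^n|f_i(\xi)|^{\gamma_i}.\tag{1.1}$$
The $\gamma_i$ are arbitrary real numbers, no $f_i$ vanishes identically, and $E$ is a union of sets defined by prescribing the signs of the $f_i$. There are two settings.

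In the *polynomial setting*, $P$ and the $f_i$ are real polynomials of degree at most $d$. In the *analytic setting*, $w$ has compact support, $P$ is real analytic near this support, and near each point of it $w$ has the form (1.1) with real analytic $f_i$.

Let
$$Ug(z,t)=\int e^{i(z\cdot\xi+tP(\xi))}w(\xi)^{1/2}g(\xi)\,d\xi .$$
We ask when one has, for all $g$ with $w^{1/2}g\in L^1$,
$$\|Ug\|_{L^q_t(\mathbf R,\,L^r_z(\mathbf R^2))}\le C\|g\|_{L^2}.\tag{1.2}$$
For $w=(1+|\xi|^2)^{-s}$ this is a Strichartz estimate for data in a Sobolev space. When $w$ is the characteristic function of a disk, it is dual to a mixed norm restriction estimate for the graph of $P$. We define
$$\mathcal K=\sup_{R,\Pi,\eta}\ |R|^{-2/r}\eta^{-2/q}\int_{\{\xi\in R:\ |P(\xi)-\Pi(\xi)|\le\eta\}}w(\xi)\,d\xi.\tag{1.3}$$
Here $R$ runs over parallelograms, $\Pi$ over affine functions, and $\eta$ over positive numbers. For $q=r$ this is the type of condition studied by Oberlin [O1].

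Without a weight, Ikromov and Müller [IM] found the exact range of the local estimate (1.2) for analytic surfaces when $q=r$. Palle [P1] treated $q\ne r$ when the coordinates are adapted or the linear height is less than 2. The general analytic case was left open.

The most studied weight is a power of $H=P_{xx}P_{yy}-P_{xy}^2$. Kenig, Ponce and Vega [KPV] introduced the estimate
$$\big\|\,|H(D)|^{\frac1{2q}}e^{itP(D)}u_0\big\|_{L^q_tL^r_z}\le C\|u_0\|_{L^2},\qquad \frac1q+\frac1r=\frac12,\tag{1.4}$$
and proved it for some classes of polynomials, such as $P_1(x)+P_2(y)$. They used a bound of $C|t|^{-1}$ for the kernel of $|H|^{1/2+i\gamma}e^{itP}$. Bounds of this kind are also known for cubic equations [BKS] and for convex analytic functions of finite type [LO], but they fail in general. The closest earlier result is due to Palle [P2]. He proved (1.4) for mixed homogeneous polynomials when $q\ge3$, with a constant depending on $P$, and showed that it can fail when $q<3$. The case $q=r=4$ has its own literature, including [CKZ] for homogeneous polynomials, [O2] for a weak type inequality, and [L] for smooth surfaces with a slightly larger power of $|H|$.

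Our main theorem is the following.

**Theorem 1.1.** Suppose $2<q<\infty$ and $2\le r<\infty$.

**a)** If (1.2) holds, then $\mathcal K\le C_0C^2$ for an absolute constant $C_0$.

**b)** In the polynomial setting, if $\mathcal K<\infty$ then (1.2) holds with $C^2=C_1\mathcal K$. Here $C_1$ depends only on $d$, $n$, the $\gamma_i$, $q$ and $r$.

**c)** In the analytic setting, (1.2) holds whenever $\mathcal K<\infty$.

Part c) includes the cases left open in [P1]. The answer comes as a sublevel set condition, and we do not rewrite it in terms of Newton polygons. We also do not treat $q=2$ or $r=\infty$. For the Hessian weight we get an explicit range.

**Theorem 1.2.** Suppose $\frac1q+\frac1r=\frac12$.

**a)** If $3\le q<\infty$, then (1.4) holds for every real polynomial $P$ on $\mathbf R^2$, with $C$ depending only on $q$ and the degree of $P$.

**b)** If $3\le q<\infty$, then (1.4) holds for every real analytic $P$, for data with $\widehat{u_0}$ supported in a fixed compact subset of the domain of $P$.

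**c)** (Palle) If $2<q<3$, both statements fail for $P=(y-x^2)^2$.

The method comes from Greenblatt's paper [G], which estimates the kernels of multipliers like (1.1). There, shears $(x,y)\to(x,y+\psi(x))$ make all the $f_i$ comparable to monomials at once, and the Van der Corput lemma is applied on each dyadic piece. We resolve $H$ and $P_{yy}$ along with the $f_i$, and we measure the resulting pieces of $we^{itP}$ as operators from $L^{r'}$ to $L^r$.

To see why kernel bounds are not enough, take $P=(y-x^2)^2$, for which $H=-8(y-x^2)$. On the strip $|x|\le1$, $y-x^2\sim\delta$, the factor $e^{itP}$ does not oscillate until $t\sim\delta^{-2}$. At that time this part of $|H|^{1/2}e^{itP}$ has a kernel of size $\delta^{3/2}$, far larger than $t^{-1}$. However, by the restriction theorem for the parabola, every bounded multiplier supported in the strip maps $L^{6/5}$ to $L^6$ with norm $O(\delta)$. The product $\delta^{1/3}\cdot\delta=t^{-2/3}$ is just the decay needed at $(q,r)=(3,6)$. We will therefore split each curved strip into a stationary part, estimated through its kernel, and a remainder, estimated through the restriction theorem. Restriction theorems for curves are also applied to thin strips in [IM].

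## 2. Resolution of singularities and the geometry of its pieces.

Implicit constants depend only on the parameters in Theorem 1.1 b) in the polynomial setting, and on $P,w,q,r$ in the analytic setting. In the analytic setting, by compactness and symmetry, we may assume $g$ is supported in the part $x>0$ of a small neighborhood of the origin. We may also assume $P$ is not affine, since otherwise $H=0$ and $\mathcal K<\infty$ forces $w=0$.

We need a version of the resolution used in [G] whose constants are uniform over polynomials. As in [PS], we get it by factoring. Let $S_1,\dots,S_k$ be those of $H,P_{yy},f_1,\dots,f_n$ that are not identically zero, and write
$$S_j(x,y)=u_j(x,y)\,c_j(x)\prod_\rho\big(y-\rho(x)\big).\tag{2.1}$$
In the polynomial setting $u_j=1$, $c_j$ is a polynomial, and the roots $\rho$ are algebraic functions. In the analytic setting we use the theorems of Weierstrass and Puiseux. Then $u_j(0,0)\ne0$, $c_j$ is a power of $x$, and the $\rho$ are convergent Puiseux series vanishing at $0$.

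We count the zero function as an extra root. If a root $\rho$ is holomorphic on a disk centered on the real axis, we call $\psi(x)=\frac12\big(\rho(x)+\overline{\rho(\bar x)}\big)$ a *center*. It is the average of two roots and equals $\operatorname{Re}\rho$ for real $x$. Given a center, put $v=y-\psi(x)$ and
$$\Phi(x,v)=P(x,\psi(x)+v),\qquad G=\Phi_{xx}-\psi''\Phi_v,\qquad \beta(x)=\frac{\Phi_{xx}(x,0)}{\psi''(x)}.\tag{2.2}$$
We use $\beta$ only when $\psi''\not\equiv0$. In the frame $(1,\psi'),(0,1)$, the Hessian of $P$ has entries $G,\Phi_{xv},\Phi_{vv}$. Thus $H=G\Phi_{vv}-\Phi_{xv}^2$.

Let $I$ be an interval with midpoint $x_I$. A function $F$ is *steady* for $I$ if it is holomorphic on the complex disk $|x-x_I|<10|I|$ and satisfies $|F(x)-F(x_I)|\le|F(x_I)|/100$ there. The zero function is steady.

**Lemma 2.1.** There are $c>0$ and $O(1)$ families of intervals with the following properties. Each family consists of intervals $x_0\pm[(1+c)^j,(1+c)^{j+1}]$ with $x_0$ and the sign fixed. The intervals cover all but finitely many points of $\mathbf R$, or an interval $(0,\epsilon_0)$ in the analytic setting. For each interval $I$, the roots are holomorphic on $|x-x_I|<10|I|$, and for all roots $\rho$ and centers $\psi$ the functions
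$$c_j,\quad \psi-\rho,\quad \psi'',\quad G(x,0),\quad \Phi_{xv}(x,0),\quad \beta'\tag{2.3}$$
are steady.

**Proof.** In the analytic setting each function in (2.3) is zero or a convergent Laurent series in a root of $x$. It is then asymptotic to a multiple of a power of $x$, so one family with $x_0=0$ and small $c$ suffices.

In the polynomial setting each function $F$ in (2.3) is a rational expression of bounded degree in $x$, three roots, and their first three derivatives. By elimination it satisfies a nontrivial equation $\sum_{j\le D}p_j(x)F^j=0$, where $D=O(1)$ and the $p_j$ are polynomials of degree at most $D$. Moreover $O(1)$ equations serve for all choices of roots. Let $\Sigma\subset\mathbf C$ consist of $0$, the zeroes of all nonzero $p_j$ and of the leading coefficients in (2.1), and the branch points of the roots. It has $O(1)$ elements.

Consider a disk with real center $x_1$ and radius $\frac12\operatorname{dist}(x_1,\Sigma)$. On it each nonzero $|p_j|$ is comparable to a constant. If $F\not\equiv0$, we can divide the equation by a power of $F$ to arrange $p_0\not\equiv0$, so $F$ has no zeroes in the disk. (Applied to $\psi''$, this shows that $\beta'$ is holomorphic.) At each point the two largest terms of the equation have comparable size. Hence $\log|F|$ is always within $O(1)$ of one of $O(1)$ fixed numbers. Since the disk is connected, $|F|\sim|F(x_1)|$ on it.

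By Cauchy's estimates, $F$ is steady for any interval with midpoint $x_1$ whose length is a small multiple of $\operatorname{dist}(x_1,\Sigma)$. For each $x_0\in\operatorname{Re}\Sigma$, we now take those intervals $x_0\pm[(1+c)^j,(1+c)^{j+1}]$ that contain a point whose nearest point in $\operatorname{Re}\Sigma$ is $x_0$. This completes the proof.

Fix one interval $I$. To each $(x,y)$ with $x\in I$ assign a center for which $|y-\psi(x)|$ is least. Up to a null set, this divides the region above $I$ into $O(1)$ sets according to $\psi$ and the sign of $v$. Fix one of these sets and call it $Z$.

An affine change of $\xi$ with Jacobian $J$ multiplies both $\mathcal K$ and the square of the best constant in (1.2) by $|J|^{2/r-1}$. So, by a change preserving the vertical direction, we may assume that
$$I=[-\tfrac12,\tfrac12],\qquad v>0\ \text{on}\ Z,\qquad \psi(0)=\psi'(0)=0,\qquad \omega:=|\psi''(0)|\in\{0,1\}.$$
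This change only multiplies the $S_j$ and the functions (2.3) by constants.

Let $\delta$ run over the integer powers of $1.01$. We call $\delta$ *occupied* if $Z$ contains a point with $\delta\le v<1.01\delta$. In the analytic setting we consider only $\delta$ up to the largest occupied value, so all points used below stay where (2.1) is valid. In the coordinates $(x,v)$ put
$$\Omega_\delta=\{|x|<2,\ |v-\delta|<\delta/20\},\qquad \Omega'_\delta=\{|x|<1,\ |v-\delta|<\delta/40\}.$$
Define $[S_j]_\delta=|c_j(0)|\prod_\rho(\delta+|\rho(0)|)$, which is nondecreasing in $\delta$.

**Lemma 2.2.** For complex $|x|<10$ and $|v|<10\delta$ one has $|S_j|\lesssim[S_j]_\delta$. If $\delta$ is occupied, then $|S_j|\sim[S_j]_\delta$ on $\Omega_\delta$, and $w\sim w_\delta$ on $\Omega_\delta$ for some constant $w_\delta\ge0$.

**Proof.** We have $y-\rho=v+(\psi-\rho)(x)$, so the upper bound follows from steadiness. Let $(x_1,y_1)\in Z$ have $v$-coordinate $v_1\in[\delta,1.01\delta)$. Since $\psi$ is the nearest center, $|y_1-\rho(x_1)|\ge v_1$. Also $|y_1-\rho(x_1)|\ge|(\psi-\rho)(x_1)|-v_1$. Hence $3|y_1-\rho(x_1)|\ge\delta+0.99|\rho(0)|$. Moving to any point of $\Omega_\delta$ changes $y-\rho$ by at most $0.06\delta+0.02|\rho(0)|$, so $|y-\rho|\ge(\delta+|\rho(0)|)/4$ on $\Omega_\delta$. In particular each $f_i$ has constant sign there, so $\chi_E$ is constant. This completes the proof.

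We set $w_\delta=0$ when $\delta$ is not occupied. Write $H_\delta=[H]_\delta$ and $A=A_\delta=[P_{yy}]_\delta$, with the value $0$ if the function vanishes identically. Put $a=|G(0,0)|$ and $b=|\Phi_{xv}(0,0)|$. Lemma 2.2 and Cauchy's estimates give, for complex $|x|<5$ and $|v|<10\delta$,
$$\Phi_{vv}=O(A),\qquad \Phi_{xv}=\Phi_{xv}(x,0)+O(A\delta),\qquad G_v=-\psi''\Phi_{vv}+O(b+A\delta).\tag{2.4}$$
Let $\ell=1$ if $\omega=0$, and $\ell=\min(1,\delta^{1/2})$ if $\omega=1$. For $t>0$ define
$$h=a\ell^2+b\ell\delta+A\delta^2,\qquad \kappa=\frac{H_\delta\ell^2\delta^2}{h^2},\qquad \sigma_\delta(t)=\frac{\ell\delta}{(1+th)^{1/2}(1+\kappa th)^{1/2}}.\tag{2.5}$$
We have $h>0$ because $P$ is not affine.

**Lemma 2.3.** Let $\delta$ be occupied and let $\xi_0=(x_0,y_0)\in\Omega_\delta'$. Put
$$T(s)=\xi_0+\ell s_1(1,\psi'(x_0))+\delta s_2(0,1),$$
and let $F$ be $h^{-1}P\circ T$ minus its first order Taylor polynomial at $0$. There is $c_0>0$ such that $T$ maps the disk $|s|\le c_0$ into $\Omega_\delta$, and on this disk
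$$|\partial^\alpha F|\lesssim_\alpha1,\qquad \|D^2F\|\sim1,\qquad |\det D^2F|\sim\kappa,\qquad |\nabla\det D^2F|\lesssim\kappa.\tag{2.6}$$
In particular $\kappa\lesssim1$.

**Proof.** In the frame $\ell(1,\psi'(x)),\ \delta(0,1)$, the entries of the Hessian of $P$ are, by (2.4) and $\omega\ell^2\le\delta$,
$$\delta^2\Phi_{vv}=O(A\delta^2),\qquad \ell\delta\Phi_{xv}=\ell\delta\Phi_{xv}(x,0)+O(A\delta^2),\qquad \ell^2G=\ell^2G(x,0)+O(b\ell\delta+A\delta^2).$$
All three are $O(h)$. On $\Omega_\delta$ we have $|\Phi_{vv}|\sim A$. Reading the formulas in order then shows that $A\delta^2$, $b\ell\delta$ and $a\ell^2$ are each bounded by a constant times the largest entry.

For small complex $s$, the point $T(s)$ has $x=x_0+\ell s_1$ and $v=v_0+\delta s_2+O(\delta|s_1|^2)$. The frames at $x$ and at $x_0$ differ by a bounded matrix of determinant one. Now (2.6) follows from Lemma 2.2 and Cauchy's estimates. This completes the proof.

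Let $M$ be a large constant, and let $\delta_0$ be small in terms of $M$. We call $\delta$ *curved* if $\omega=1$ and $\delta<\delta_0$, and *flat* otherwise. For curved $\delta$ we have $\ell=\delta^{1/2}$, and $h/\delta=a+b\delta^{1/2}+A\delta$ is nondecreasing in $\delta$. A curved $\delta$ has

- *type I* if $a\ge M(b\delta^{1/2}+A\delta)$;
- *type II* if it does not have type I and $A\delta\ge Mb\delta^{1/2}$;
- *type III* otherwise.

Any value below a type I value also has type I. Constants may depend on $M$, except in terms written as $O(\cdot/M)$.

**Lemma 2.4. a)** For type I we have $h\sim a\delta$, and for complex $|x|<5$, $|v|<10\delta$,
$$|G-G(0,0)|\le a/10,\qquad \delta^{1/2}\Phi_{xv}=O(a/M),\qquad \delta\Phi_{vv}=O(a/M).\tag{2.7}$$

**b)** For occupied $\delta$ of type II, $|G|\sim h/\delta$ on $\Omega_\delta$, and $\kappa\sim1$.

**c)** For occupied $\delta$ of type III, $|\Phi_{xv}|\sim b\sim h\delta^{-3/2}$ on $\Omega_\delta$. Moreover $\kappa\sim1$, except for $O(1)$ values of $\delta$.

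**Proof.** Part a) follows from (2.4) and steadiness.

In part b) we have $h\sim A\delta^2$. The constants in the rest of this paragraph do not depend on $M$. By (2.4), $|G_v|\sim A$ on $\Omega_\delta$, so $|G|\gtrsim A\delta$ at some point of $\Omega_\delta$. Also $\Phi_{xv}^2\lesssim(M^{-2}+\delta)A^2\delta$. Therefore $|H|\gtrsim A^2\delta$ at that point, and by Lemma 2.2 the same holds on all of $\Omega_\delta$. Hence $|G\Phi_{vv}|\ge|H|-\Phi_{xv}^2\gtrsim A^2\delta$ on $\Omega_\delta$, which gives both claims.

In part c) we have $A\delta<Mb\delta^{1/2}$ and $a<M(M+1)b\delta^{1/2}$. So $h\sim b\delta^{3/2}$, and $|\Phi_{xv}|\sim b$ by (2.4). Furthermore $|G\Phi_{vv}|\lesssim b^2(A\delta^{1/2}/b)$. Thus $|H|\sim b^2$, which means $\kappa\sim1$, as soon as $A\delta^{1/2}/b$ is below a small constant. This ratio is less than $M$ and grows at least as fast as $\delta^{1/2}$, so there are only $O(1)$ exceptions. This completes the proof.

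When $\omega=1$, put $\tau=|\beta'(0)|$ and $L(\eta)=\min(1,(\eta/\tau)^{1/3})$, with $L=1$ if $\tau=0$. Since $\beta=\Phi_v(x,0)+G(x,0)/\psi''$, for curved $\delta$ we have
$$\tau\lesssim a+b,\qquad b\lesssim a+\tau,\qquad L(\eta)\gtrsim\delta^{1/2}\ \text{ when }\eta\ge h.\tag{2.8}$$

The next lemma is the only place where $\mathcal K$ enters the proof of sufficiency.

**Lemma 2.5.** The following hold for all $t,\eta>0$, with a constant $\mathcal A\lesssim\mathcal K$:
$$w_\delta\,\sigma_\delta(t)^{1-2/r}\le\mathcal A\,t^{-2/q}\quad\text{for all }\delta,\tag{2.9}$$
$$L(\eta)^{1-6/r}\sum_{\delta\ \text{curved},\ h\le\eta}w_\delta\,\delta\ \le\ \mathcal A\,\eta^{2/q}\quad\text{if }\omega=1.\tag{2.10}$$

**Proof.** Take $F$ as in Lemma 2.3, and rotate so that $F_{12}(0)=0$ and $|F_{11}|\sim1$ near $0$. Since $F_{22}=(\det D^2F+F_{12}^2)/F_{11}$, we have
$$\partial_2F_{12}=\partial_1F_{22}=O(\kappa+|F_{12}|).$$
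By Gronwall's inequality, $F_{12}$ and $F_{22}$ are $O(\kappa)$ on the $s_2$-axis. Taylor's formula in $s_1$ then gives $F=O(s_1^2+\kappa s_2^2)$. Consider a rectangle at the origin whose sides are small multiples of $(1+th)^{-1/2}$ and $(1+\kappa th)^{-1/2}$. Its image under $T$ is a parallelogram in $\Omega_\delta$ of area $\sim\sigma_\delta(t)$, on which $P$ is within $O(1/t)$ of an affine function. This gives (2.9).

For (2.10), let $L=L(\eta)$, $\Pi=\Phi(0,0)+\Phi_x(0,0)x+\beta(0)y$, and $Q=P-\Pi$, viewed as a function of $(x,v)$. Suppose $h\le\eta$, $|x|\le L$ and $0\le v\le2\delta$. The function $Q(x,0)$ and its first derivative vanish at $0$, and
$$Q_{xx}(x,0)=\psi''(x)(\beta(x)-\beta(0))=O(\tau L),$$
$$Q_v=\beta(x)-\beta(0)-G(x,0)/\psi''+O(A\delta)=O(\tau L+h/\delta).$$
Since $\delta\lesssim L^2$, we get $Q=O(\tau L^3+h)=O(\eta)$. All these points lie in a rectangle of area $O(L^3)$, and the sets $\Omega_\delta$ have bounded overlap. So (1.3) gives (2.10). This completes the proof.

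## 3. Proofs of the estimates of Theorems 1.1 and 1.2.

We begin by recalling two one-dimensional facts (see Chapter VIII of [S] and Section 1.1 of [So]).

**Lemma 3.1. a)** (Van der Corput) If $|\phi''|\ge\Lambda$ on an interval, the integral of $e^{i\phi}k$ over it is $O\big(\Lambda^{-1/2}(\|k\|_\infty+\|k'\|_1)\big)$. If instead $\phi'$ is monotone and $|\phi'|\ge\Lambda$, the same holds with $\Lambda^{-1}$ in place of $\Lambda^{-1/2}$.

**b)** (Stationary phase) Suppose $\phi(s,u)$ and $\chi(s,u)$ have bounded derivatives on a rectangle, and $\chi$ has compact support in $s$. Suppose $|\phi_{ss}|\gtrsim1$ and $\phi_s(s(u),u)=0$. Then for $\Lambda\gtrsim1$,
$$\int e^{i\Lambda\phi(s,u)}\chi(s,u)\,ds=\Lambda^{-1/2}e^{i\Lambda\phi(s(u),u)}k(u),\qquad |k|+|k'|\lesssim1.$$

**Lemma 3.2.** Let $F$ satisfy (2.6), and let $\chi$ have bounded derivatives and support in $|s|\le c_0/2$. For $\Lambda\ge1$ and $\zeta\in\mathbf R^2$,
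$$\Big|\int e^{i(\Lambda F(s)+\zeta\cdot s)}\chi(s)\,ds\Big|\lesssim\frac{\gamma}{\Lambda^{1/2}(1+\kappa\Lambda)^{1/2}}\Big(1+\frac{|\zeta|}\Lambda\Big)^{-2}$$
with $\gamma=1$. If the phase has no critical point in $|s|\le c_0$, one may take $\gamma=(1+\kappa\Lambda)^{-1/2}$.

**Proof.** If $|\zeta|\ge C\Lambda$, integration by parts gives $O(|\zeta|^{-4})$, which suffices. Otherwise use a partition of unity to reduce to $\chi$ supported in a disk of small radius $\epsilon$. After a rotation, $|F_{11}|\sim1$ on a much larger disk.

If the $s_1$-derivative of the phase at the center exceeds $C\epsilon\Lambda$ in size, integration by parts gives $O(\Lambda^{-2})$. If not, this derivative has a zero within $O(\epsilon)$ of the center for each $s_2$ within $2\epsilon$ of the center. Lemma 3.1 b) turns the integral into $\Lambda^{-1/2}\int e^{i\phi(s_2)}k(s_2)\,ds_2$, where $\phi''=\Lambda\det D^2F/F_{11}$ has size $\kappa\Lambda$. Lemma 3.1 a) and the trivial bound give the first claim.

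If there is no critical point, the monotone function $\phi'$ has no zero within $\epsilon$ of the support of $k$. Then $|\phi'|\gtrsim\kappa\Lambda$ on that support, which gives the second claim. This completes the proof.

For a multiplier $m$, let $\check m(z)=\int e^{iz\cdot\xi}m(\xi)\,d\xi$, and let $\|m\|_{(r)}$ be its norm from $L^{r'}(\mathbf R^2)$ to $L^r(\mathbf R^2)$.

**Lemma 3.3. a)** Suppose $\omega=1$, $m$ is supported in $|x|\le1$, and $|m|\le\epsilon(1+|v|/\delta)^{-2}$. Then
$$\|m\|_{(r)}\lesssim\epsilon\,\delta^{\frac32(1-\frac2r)}\quad(2\le r\le6),\qquad \|m\|_{(r)}\lesssim(\epsilon\delta)^{6/r}\|\check m\|_\infty^{1-6/r}\quad(r>6).$$

**b)** Suppose finitely many multipliers $n_j$ and numbers $\sigma_j>0$ satisfy $\sum|n_j|\lesssim1$ and $\sum\sigma_j^{-1}|\check n_j|\lesssim1$ pointwise. Then
$$\Big\|\sum\lambda_jn_j\Big\|_{(r)}\lesssim\sup_j|\lambda_j|\,\sigma_j^{1-2/r}.$$

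**Proof.** The restriction theorem for plane curves of nonzero curvature ([S], Chapter IX) gives $\int_{-1}^1|\hat f(x,\psi(x)+v)|^2dx\lesssim\|f\|_{6/5}^2$, uniformly in $v$. Integrating in $v$ and using the Cauchy–Schwarz inequality yields $\|m\|_{(6)}\lesssim\epsilon\delta$. Part a) follows by interpolation with $r=2$ or $r=\infty$. For part b), apply Stein's interpolation theorem to $\sum\lambda_j\sigma_j^{1-2/r-\zeta}n_j$ on the strip $0\le\operatorname{Re}\zeta\le1$. This completes the proof.

Choose nonnegative bump functions $\chi$ and $\chi_1$ so that $\chi(x)\chi_1(v/\delta)$ has compact support in $\Omega_\delta'$ and equals $1$ when $x\in I$ and $\delta\le v\le1.01\delta$. Fix $t>0$, write $\sigma_\delta=\sigma_\delta(t)$, and put
$$m_\delta=\chi(x)\chi_1(v/\delta)e^{itP},\qquad \Theta(x,v)=z_1x+z_2(\psi(x)+v)+t\Phi(x,v).$$
Thus $\check m_\delta(z)=\iint e^{i\Theta}\chi(x)\chi_1(v/\delta)\,dx\,dv$. We will often use
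$$\Theta_v=z_2+t\Phi_v,\qquad \Theta_{xx}=tG+\psi''\Theta_v.\tag{3.1}$$

**Lemma 3.4.** If $\delta$ is curved and $\eta=\max(h,1/t)$, then $\|\check m_\delta\|_\infty\lesssim\delta L(\eta)$.

**Proof.** If $\tau\le C\eta$, take absolute values. Suppose $\tau>C\eta$. By (2.4) and (2.8), $\Phi_{xx}(x,v)-\Phi_{xx}(x,0)=O(\tau\delta+h)$, also for complex $x$. Therefore
$$\partial_x(\Theta_{xx}/\psi'')=t\big(\beta'+O(\tau\delta+h)\big),$$
which has size $t\tau$. For fixed $v$, the set where $|\Theta_{xx}/\psi''|\le(t\tau)^{2/3}$ is an interval of length $O((t\tau)^{-1/3})$. Outside it, Lemma 3.1 a) bounds the $x$ integral by $O((t\tau)^{-1/3})$. Since $1/t\le\eta$, the lemma follows.

The next lemma is the main step. For $\delta$ of type I put $\mu_\delta=tH_\delta\delta^2/a$, so that $\mu_\delta\sim\kappa th$ and $\mu_\delta/\delta^2$ is nondecreasing. Let $\mathcal D$ be the set of all $\delta$ of type I with $th>1$ and $\mu_\delta<1$, occupied or not. It is a finite set of consecutive values. Let $\mathcal D'$ be the set of the remaining occupied curved $\delta$ with $th>1$.

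**Lemma 3.5.** For $\delta\in\mathcal D\cup\mathcal D'$ one can write $m_\delta=m'_\delta+m''_\delta$ so that the following hold.

**a)** $m''_\delta$ is supported in $|x|\le1$, and $|m''_\delta|\lesssim_N(th)^{-N}(1+|v|/\delta)^{-2}$ for every $N$.

**b)** $|\check m'_\delta|\lesssim\sigma_\delta$, and $\sum_{\delta\in\mathcal D'}\sigma_\delta^{-1}|\check m'_\delta(z)|\lesssim1$ for every $z$.

**c)** If $n_\delta=m'_\delta-(1.01)^{-1}m'_{1.01\delta}$, then $\sum\sigma_\delta^{-1}|\check n_\delta(z)|\lesssim1$ for every $z$. The sum is over all $\delta\in\mathcal D$ but the largest.

**Proof.** We first cut $m_\delta$ into pieces $m_{\delta,\theta}$, each with a base point $(x_\theta,v_\theta)$.

For types II and III, put $\nu=c_1th/\delta$. Use a smooth partition of unity in $(x,v)$ adapted to a grid of $c_2\ell$ by $c_2\delta$ rectangles, with centers $(x_\theta,v_\theta)$. Here $c_1$ is small in terms of $M$, and $c_2$ is small in terms of $c_1$.

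For type I, let $\delta_*$ be the largest value of type I, and put $\ell_*=\delta_*^{1/2}$ and $\nu=ta/20$. Use a partition $\chi(x)=\sum\chi_\theta(x)$ adapted to the intervals $|x-x_\theta|\le\ell_*$ with $x_\theta\in\ell_*\mathbf Z$, and put $v_\theta=0$. These choices are the same for all $\delta$ of type I.

In each case $\nu\delta\sim th$. By (2.4) or (2.7), $|t\Phi_v-t\Phi_v(x_\theta,v_\theta)|\le\nu$ on the support of $m_{\delta,\theta}$. Let $\phi_0$ be a bump function equal to $1$ on $[-2,2]$ and supported in $[-3,3]$, and define $m'_\delta$ by
$$\check m'_\delta(z)=\sum_\theta\phi_0\big(\Theta_v(x_\theta,v_\theta)/\nu\big)\,\check m_{\delta,\theta}(z).\tag{3.2}$$

*Proof of a).* The cutoff in (3.2) depends only on $z_2$, so it acts on $m_{\delta,\theta}$ for each fixed $x$ separately. Let $J(z_2)=\int e^{iz_2v}m_{\delta,\theta}\,dv$ and $\lambda=|\Theta_v(x_\theta,v_\theta)|$. Where the cutoff is not $1$ we have $\lambda\ge2\nu$, so $|\Theta_v|\sim\lambda$ on the support. Also $|t\partial_v^j\Phi|\lesssim\nu\delta^{1-j}$ for $j\ge2$. Integration by parts gives
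$$|\partial_{z_2}^jJ|\lesssim\delta^{1+j}(\delta\lambda)^{-N}.$$
Multiply by $1-\phi_0$ and invert the Fourier transform, integrating by parts twice in $z_2$ when $|v|>\delta$. This gives the bound in a) for each $\theta$. Each $x$ belongs to only $O(1)$ of the pieces, so a) follows.

*Critical points.* Fix $z$ from now on, and call $\delta\in\mathcal D'$ *critical* if $\Theta$ has a critical point in $\Omega_\delta$. If $H\not\equiv0$, these points are isolated solutions of $t\nabla P=-z$, because $H\ne0$ on $\Omega_\delta$. Their number is $O(1)$. For polynomials this is Bézout's theorem. In the analytic setting it holds because the fibers of an analytic map, restricted to a compact semianalytic set, have a bounded number of components ([BM], Theorem 3.14). So if $H\not\equiv0$, only $O(1)$ values of $\delta$ are critical. If $H\equiv0$, then $\mathcal D'$ contains only the $O(1)$ exceptional values of Lemma 2.4 c).

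*Types II and III.* Apply Lemmas 2.3 and 3.2 to each $\theta$, with $\Lambda=th$ and $\zeta=(\ell\Theta_x,\delta\Theta_v)$ evaluated at $(x_\theta,v_\theta)$. We obtain
$$|\check m'_\delta(z)|\lesssim\sigma_\delta\gamma_\delta\sum_{\theta:\ |\Theta_v(x_\theta,v_\theta)|\le3\nu}\Big(1+\frac{\ell\,|\Theta_x(x_\theta,v_\theta)|}{th}\Big)^{-2}.\tag{3.3}$$
Here $\gamma_\delta=1$ if $\delta$ is critical, and $\gamma_\delta=(1+\kappa th)^{-1/2}$ otherwise. We claim the sum in (3.3) is $O(1)$. The grid has $O(1)$ rows, so fix $v_\theta$ and consider the set $X=\{x:|\Theta_v(x,v_\theta)|\le3\nu\}$.

For type III, Lemma 2.4 c) gives $|\Theta_{xv}|\gtrsim\nu/\ell$. So $X$ is an interval of length $O(\ell)$, and the sum has $O(1)$ terms.

For type II, $X$ is covered by $O(1)$ intervals on which $|\Theta_v|\le4\nu$. Indeed, by (2.4), $\Theta_v$ is monotone in $x$ if $b\ge CA\delta$, and $|\Theta_{xv}|\lesssim\nu$ otherwise. On each such interval, (3.1) and Lemma 2.4 b) give $|\Theta_{xx}|\gtrsim th/\ell^2$, since $c_1$ is small. So the numbers $\ell\Theta_x(x_\theta,v_\theta)/(th)$ coming from one interval are $\gtrsim1$ apart, and the claim follows.

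By Lemma 2.4, $\kappa\sim1$ with $O(1)$ exceptions. Since $h/\delta$ is nondecreasing and $th>1$, we get $\sum\gamma_\delta\lesssim1$. This proves b) for types II and III.

*Type I.* Put $\Lambda_*=ta\delta_*\gtrsim1$. Only those $\theta$ with $|\Theta_v(x_\theta,0)|\le3\nu$ contribute to (3.2). Since $\Phi_{xv}(x,0)$ is steady, the set where $|\Theta_v(x,0)|\le3\nu$ is an interval. On it $|\Theta_{xx}(x,0)|\sim ta$, by (3.1) and (2.7). So the numbers $\ell_*\Theta_x(x_\theta,0)/\Lambda_*$ are $\gtrsim1$ apart.

For such a $\theta$, (2.7) gives $|\Theta_v|\le4\nu$ and $|\Theta_{xx}|\sim ta$ for complex $|x-x_\theta|<4\ell_*$, $|v|<4\delta_*$. Use the variables $s=(x-x_\theta)/\ell_*$ and $u=v/\delta_*$. For $|s|\le3$ and $0\le u\le2$, all derivatives of $\Theta$ of order at least two are $O(\Lambda_*)$, and
$$|\Theta_{ss}|\sim\Lambda_*,\qquad \Theta_{su}=O(\Lambda_*/M).$$
Note also that for the $\delta$ under consideration
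$$\sigma_\delta\sim\delta\,(ta)^{-1/2}(1+\mu_\delta)^{-1/2}\gtrsim\delta\ell_*\Lambda_*^{-1}.\tag{3.4}$$

Suppose first that $\Theta_s(s,0)$ has no zero with $|s|\le2$. Then $|\Theta_s|\gtrsim\Lambda_*+\ell_*|\Theta_x(x_\theta,0)|$ for $|s|\le1$ and $0\le u\le2$. After two integrations by parts in $s$, all such $\theta$ together contribute $O(\delta\ell_*\Lambda_*^{-2})$ to $\check m'_\delta(z)$. By (3.4) this is $O(\sigma_\delta/(th))$, which is acceptable in both b) and c).

There remain $O(1)$ values of $\theta$, and they do not depend on $\delta$. For each of them, $\Theta_x$ vanishes along a curve $x=x(v)$, $0\le v\le2\delta_*$, lying in $|s|<3$. Put $\Theta^*(v)=\Theta(x(v),v)$. By Lemma 3.1 b), the contribution of $\theta$ is a bounded multiple, independent of $\delta$, of
$$(ta)^{-1/2}\int e^{i\Theta^*(v)}k(v)\varphi(v)\,dv,\qquad |k|+\delta_*|k'|\lesssim1.\tag{3.5}$$
For $m'_\delta$ we have $\varphi=\chi_1(v/\delta)$. For $n_\delta$ we have $\varphi=\chi_1(v/\delta)-(1.01)^{-1}\chi_1(v/(1.01\delta))$, which has integral zero.

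Let $p=(\Theta^*)'=\Theta_v(x(v),v)$. By (3.1),
$$p'=\frac{\Theta_{xx}\Theta_{vv}-\Theta_{xv}^2}{\Theta_{xx}}=\frac{t^2H}{\Theta_{xx}}+\frac{t\psi''\Phi_{vv}}{\Theta_{xx}}\,p.$$
The coefficient of $p$ is $O(1/\delta_*)$. So there is an integrating factor $\mathcal E\sim1$, with $\mathcal E(0)=1$ and $|\mathcal E'|\lesssim1/\delta_*$, such that $\tilde p=\mathcal Ep$ satisfies $|\tilde p'|\sim t|H|/a$. By Lemma 2.2, $|\tilde p'|\lesssim\mu_\delta/\delta^2$ for $v\le2\delta$. If $\delta$ is occupied, then $|\tilde p'|\sim\mu_\delta/\delta^2$ for $|v-\delta|<\delta/20$.

One integration by parts, using $1/p=\mathcal E/\tilde p$, shows the following. On an interval where $|\tilde p|\ge\lambda$, the integral in (3.5) is $O(1/\lambda)$, provided $\tilde p$ is monotone or $|\tilde p'|\lesssim\lambda/\delta$ there.

Let $\delta\in\mathcal D'$, so that $\mu_\delta\ge1$. The set where $|\tilde p|\le\mu_\delta^{1/2}/\delta$ meets the support of $\varphi$ in an interval of length $O(\delta\mu_\delta^{-1/2})$. Hence the integral in (3.5) is $O(\delta\mu_\delta^{-1/2})$. If $\delta$ is not critical, then $\tilde p$ has no zero with $|v-\delta|<\delta/20$. In that case $|\tilde p|\gtrsim\mu_\delta/\delta$ on the support of $\varphi$, and the integral is $O(\delta/\mu_\delta)$. In view of (3.4) and $\sum_{\mu_\delta\ge1}\mu_\delta^{-1/2}\lesssim1$, this proves b) for these $\delta$.

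Finally let $\delta\in\mathcal D$. The trivial bound in (3.5) gives $|\check m'_\delta|\lesssim\sigma_\delta$. For $v\le2\delta$ we have $\tilde p=p(0)+O(\mu_\delta/\delta)$. So if $\delta|p(0)|\ge C$, the integral in (3.5) is $O(1/|p(0)|)$. We also have
$$e^{i\Theta^*(v)}k(v)-e^{i\Theta^*(0)}k(0)=O\big(\delta|p(0)|+\mu_\delta+\delta/\delta_*\big).$$
Therefore, when $\varphi$ has integral zero, (3.5) is bounded by a constant times
$$\sigma_\delta\Big(\min\big(\delta|p(0)|,\ (\delta|p(0)|)^{-1}\big)+\mu_\delta+\delta/\delta_*\Big).$$
The expression in parentheses has bounded sum over $\mathcal D$. This proves c) and completes the proof of Lemma 3.5.

**Lemma 3.6.** Suppose (2.9) holds, and if $r>6$ suppose also that (2.10) holds. Then (1.2) holds with $C^2\lesssim\mathcal A$ for all $g$ supported in $Z$.

**Proof.** We may assume that only finitely many $w_\delta$ are nonzero. We use two standard facts.

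First, suppose $W\ge0$ and $\|We^{itP}\|_{(r)}\lesssim\mathcal A\,t^{-2/q}$ for $t>0$. By taking adjoints the same bound holds for $-t$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality then give (1.2), with $C^2\lesssim\mathcal A$, for every weight bounded by a constant times $W$. This is where we need $2<q<\infty$.

Second, suppose the spatial Fourier transforms of functions $u_j$ are supported where $\pm(x-x_0)\sim\lambda^j$, for some fixed $\lambda>1$, or in the corresponding sets in $y$. The Littlewood–Paley and Minkowski inequalities give
$$\Big\|\sum u_j\Big\|_{L^q_tL^r_z}\lesssim\Big(\sum\|u_j\|_{L^q_tL^r_z}^2\Big)^{1/2}.\tag{3.6}$$
This reduction is used in the same way in [CKZ] and [P2].

Let $\delta$ be flat and occupied. Then $\ell\sim1$, so $m_\delta$ is a sum of $O(1)$ pieces to which Lemmas 2.3 and 3.2 apply. Together with the trivial bound for $th\le1$, they give $\|\check m_\delta\|_\infty\lesssim\sigma_\delta$. By Lemma 3.3 b) and (2.9), $w_\delta\|m_\delta\|_{(r)}\lesssim\mathcal A\,t^{-2/q}$. This gives (1.2) for each flat piece. On all but $O(1)$ of these pieces we have $y\sim\delta$, so (3.6) adds the estimates.

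For the curved pieces it suffices to prove
$$\Big\|\sum_{\delta\ \text{curved}}w_\delta m_\delta\Big\|_{(r)}\lesssim\mathcal A\,t^{-2/q}.\tag{3.7}$$
Taking $t=1/h$ in (2.9) gives
$$w_\delta\,\delta^{\frac32(1-\frac2r)}\lesssim\mathcal A\,h^{2/q}.\tag{3.8}$$
Because $h/\delta$ is nondecreasing, the sums of powers of $h$ below are dominated by geometric series.

*The terms with $th\le1$.* If $r\le6$, Lemma 3.3 a) and (3.8) bound their total by a constant times $\mathcal A\sum_{th\le1}h^{2/q}\lesssim\mathcal A\,t^{-2/q}$. If $r>6$, Lemmas 3.3 a) and 3.4 bound it by a constant times $L(1/t)^{1-6/r}\sum_{th\le1}w_\delta\delta$. This is at most $\mathcal A\,t^{-2/q}$ by (2.10).

*The terms $m''_\delta$ with $th>1$.* By Lemma 3.4, Lemma 3.5 b) and (2.8),
$$\|\check m''_\delta\|_\infty\lesssim\delta L(h)+\delta^{3/2}\lesssim\delta L(h).$$
Apply Lemma 3.3 a) with $\epsilon\sim(th)^{-N}$ and $N$ large. Using (3.8) when $r\le6$, and (2.10) with $\eta=h$ when $r>6$, we get
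$$w_\delta\|m''_\delta\|_{(r)}\lesssim\mathcal A\,h^{2/q}(th)^{-1}.$$
Since $2/q<1$, these bounds add up to $O(\mathcal A\,t^{-2/q})$.

*The terms $m'_\delta$ with $th>1$.* By Lemma 3.5 a), $\sum|m'_\delta|\le\sum|m_\delta|+\sum|m''_\delta|\lesssim1$. So for the sum over $\mathcal D'$ the required bound follows from Lemma 3.5 b), Lemma 3.3 b) and (2.9).

For $\mathcal D$ we sum by parts. Let $\delta_1$ be the largest element of $\mathcal D$, and put
$$\lambda_\delta=\delta^{-1}\sum_{\delta'\in\mathcal D,\ \delta'\le\delta}w_{\delta'}\,\delta'.$$
Then
$$\sum_{\delta\in\mathcal D}w_\delta m'_\delta=\sum_{\delta\in\mathcal D,\ \delta<\delta_1}\lambda_\delta n_\delta+\lambda_{\delta_1}m'_{\delta_1}.$$
On $\mathcal D$ we have $\sigma_\delta\sim\delta(ta)^{-1/2}$. So (2.9) bounds $w_\delta\delta$ by a fixed multiple of $\delta^{2/r}$. Since $r<\infty$, summing this geometric series gives $\lambda_\delta\sigma_\delta^{1-2/r}\lesssim\mathcal A\,t^{-2/q}$. Lemma 3.5 b), c) and Lemma 3.3 b) now give the required bound. This proves (3.7) and completes the proof of Lemma 3.6.

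**Proofs of Theorem 1.1 b) and c).** By Lemmas 2.5 and 3.6, (1.2) holds with $C^2\lesssim\mathcal K$ for $g$ supported in one set $Z$. There are $O(1)$ such sets above each interval $I$, so the same holds for $g$ supported above $I$. We add over the intervals of one family of Lemma 2.1 using (3.6), and then add over the $O(1)$ families. This completes the proofs.

**Proofs of Theorem 1.2 a) and b).** We may assume $H\not\equiv0$. Take $w=|H|^{1/q}$, multiplied in part b) by the characteristic function of a small disk. Since $2/q=1-2/r$, the inequality (1.4) is unchanged by affine changes of $\xi$, so we may work in the coordinates of Section 2. There $w_\delta\lesssim H_\delta^{1/q}$, and by (2.5),
$$\sigma_\delta(t)\le\frac{\ell\delta}{\kappa^{1/2}th}=\frac1{tH_\delta^{1/2}}.$$
Hence (2.9) holds with $\mathcal A\lesssim1$. The condition $q\ge3$ is the same as $r\le6$, so (2.10) is not needed. Lemma 3.6 applies, and we add over the sets $Z$ as before. This completes the proofs.

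## 4. Proofs of necessity and sharpness.

**Proof of Theorem 1.1 a).** Fix $R$, $\Pi$ and $\eta$, and let $\xi_R$ be the center of $R$. Let $Y$ be a measurable subset of $\{\xi\in R:|P-\Pi|\le\eta\}$ on which $w$ is bounded, and take $g=w^{1/2}\chi_Y$. Suppose that $|t|\le1/(2\eta)$ and that
$$|(z+t\nabla\Pi)\cdot(\xi-\xi_R)|\le\tfrac12\quad\text{for all }\xi\in R.$$
On $Y$ the phase $z\cdot\xi+tP(\xi)$ is then within $1$ of a constant, so $|Ug(z,t)|\ge(\cos1)\int_Yw$. For each such $t$, the set of these $z$ has area comparable to $|R|^{-1}$. Therefore (1.2) implies
$$|R|^{-1/r}\eta^{-1/q}\int_Yw\ \lesssim\ C\Big(\int_Yw\Big)^{1/2}.$$
Taking the supremum over $Y$, $R$, $\Pi$ and $\eta$ gives $\mathcal K\lesssim C^2$, as desired.

It follows that (2.9) and (2.10), taken over all the sets $Z$, are themselves necessary and sufficient for (1.2). They involve only the sizes of finitely many algebraic functions or Puiseux series, and they are usually the easiest form of the criterion to check.

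**Proof of Theorem 1.2 c).** The obstruction is the one found in [P2]. For $P=(y-x^2)^2$ we have $|H|=8|y-x^2|$. In (1.3) take $R$ to be a fixed small square centered at the origin, $\Pi=0$, and $\eta=\delta^2$. With $w=|H|^{1/q}$, the integral is comparable to $\delta^{1+1/q}$. So $\mathcal K\gtrsim\delta^{1-3/q}$ for all small $\delta$, even if $w$ is cut off to a neighborhood of the origin. If $q<3$ then $\mathcal K=\infty$, and (1.4) fails by Theorem 1.1 a). This completes the proof.
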